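# Mixing times for the open ASEP in the maximal current phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the order of the mixing time of the open asymmetric simple exclusion process (ASEP) on a segment of length $N$ in the whole maximal current phase, and within distance of order $N^{-1/2}$ of it. If $1-q\asymp N^{-\kappa}$ for some $\kappa\in[0,\frac12]$, the mixing time is of order $N^{3/2+\kappa}$. For $\kappa=\frac12$, we assume that the boundary rates are bounded away from zero. Ferrari and Schmid proved this at the triple point, with poly-logarithmic corrections for $\kappa=\frac12$, and conjectured both extensions. The proof uses a self-duality of the height function, a pathwise comparison of boundary conditions, the clustering of second class particles and, for $\kappa=\frac12$, the Gärtner transform.

## 1. Introduction

The open ASEP describes biased particles which move on a segment, subject to exclusion, between two reservoirs. When both reservoirs are fast enough, the current is limited by the bulk of the segment. This is the maximal current phase. Perturbations then have no macroscopic drift, and the Kardar–Parisi–Zhang (KPZ) exponents predict that they need a time of order $N^{3/2}$ to leave the segment.

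Ferrari and Schmid [FS] confirmed this prediction for the mixing time at the triple point, the corner of the maximal current phase. We prove it in the entire phase. We also remove their logarithmic corrections in the scaling regime of the open KPZ equation.

### 1.1. Model and results

The **open ASEP** $(\eta_t)_{t\ge0}$ is the following Markov chain on $\Omega_N=\{0,1\}^N$. A particle jumps to an empty right neighbor at rate $1$, and to an empty left neighbor at rate $q\in(0,1)$. Site $1$ is filled at rate $\alpha>0$ and emptied at rate $\gamma\ge0$. Site $N$ is emptied at rate $\beta>0$ and filled at rate $\delta\ge 0$. All parameters may depend on $N$. We write
$$\epsilon:=1-q,\qquad T:=N^{3/2}/\epsilon .$$

Let $C\ge0\ge D$ be the roots of $\alpha z^2-(\epsilon-\alpha+\gamma)z-\gamma$, and let $A\ge 0\ge B$ be the roots of $\beta z^2-(\epsilon-\beta+\delta)z-\delta$. The **effective densities** are $\rho_{\mathsf L}=1/(1+C)$ and $\rho_{\mathsf R}=A/(1+A)$. The **maximal current phase** is the region $A,C\le1$, and the **triple point** is $A=C=1$. With $\mu$ the stationary distribution and $p\in(0,1)$, the **mixing time** is
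$$t^N_{\rm mix}(p):=\inf\Big\{t\ge0:\max_{\eta\in\Omega_N}\|\mathbb P(\eta_t\in\cdot\mid\eta_0=\eta)-\mu\|_{\rm TV}<p\Big\}.$$

Our standing assumption is that for some constant $R\ge1$,
$$\alpha,\beta,\gamma,\delta\le R,\qquad \rho_{\mathsf L}\ge\tfrac12-RN^{-1/2},\qquad\rho_{\mathsf R}\le\tfrac12+RN^{-1/2}.\tag{1.1}$$
This allows all bounded rates with $A,C\le1$. No relation such as Liggett's condition is imposed.

**Theorem 1.1.** *Assume (1.1) and $(1-q)\sqrt N/\log N\to\infty$. Then for every $p\in(0,1)$,*
$$t^N_{\rm mix}(p)\asymp\frac{N^{3/2}}{1-q}.$$
*In particular, the mixing time is of order $N^{3/2+\kappa}$ if $1-q\asymp N^{-\kappa}$ with $\kappa\in[0,\frac12)$.*

This contains Theorem 1.1 of [FS], where $A,C=1+\mathcal O(N^{-1/2})$, and proves the conjecture stated after it. For constant parameters, the order $N^{3/2}$ was conjectured by Gantert, Nestoridi and Schmid [GNS]. The next result covers $\kappa=\frac12$.

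**Theorem 1.2.** *Assume (1.1), $R^{-1}\le(1-q)\sqrt N\le R$ and $\alpha,\beta,\gamma,\delta\ge R^{-1}$. Then for every $p\in(0,1)$,*
$$t^N_{\rm mix}(p)\asymp N^2.$$

At the triple point and under Liggett's condition, Theorem 1.2 of [FS] gives $N^2/\log N\lesssim t^N_{\rm mix}(p)\lesssim N^2\log^3N$, and the order $N^2$ is conjectured there. All four boundary rates tend to $\frac12$ in that setting, so Theorem 1.2 applies.

Both proofs use a bound on the lifetime of a single second class particle, which holds in every environment.

**Theorem 1.3.** *Under the assumptions of either theorem, there is $c_0>0$ such that the following holds for large $N$. For any two configurations which differ at one site, their coalescence time $\tau_{\rm exit}$ under the basic coupling satisfies*
$$\mathbb P(\tau_{\rm exit}>t)\le2e^{-c_0t/T}\qquad\text{for all }t\ge0.$$

We do not treat the range $1\ll(1-q)\sqrt N\lesssim\log N$, nor the question of cutoff.

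### 1.2. Related work

Mixing times for the open ASEP were first studied in [GNS], where they are shown to be of order $N$ in the high and low density phases. For the open TASEP, where $q=\gamma=\delta=0$, last passage percolation gives the order $N^{3/2}$ in the maximal current phase [Sc, SS] and cutoff in the high and low density phases [ES]. For $q>0$, the results of [FS] are, to our knowledge, the best previous ones. Their method uses that the current is sensitive to the boundary rates near the triple point, which is not expected inside the maximal current phase.

Much more is known about the stationary distribution. We use its description by Askey–Wilson measures [USW, BW]. Sharp approximations for fixed parameters were recently obtained by Schmid and Yang [SY]. Scaling limits of the dynamics are known for the weakly asymmetric open ASEP at the triple point [CS, Pa] and for the periodic ASEP [ACS]. We do not rely on these limits.

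Several of our tools are adapted from earlier work.

- The duality in Section 3.2 is a version for $q>0$ of the skew-time reversibility of the TASEP; see [MQR]. Its weights are modeled on the Hall–Littlewood Gibbs weights [CD] and on the $q$-oscillator transfer matrices of the open ASEP [LP]. The functional $\Phi$ built from it resembles the corrector for the periodic KPZ equation [GK].
- Lemma 2.1(a) is an analogue of the identity of Rains and of Emrah, Janjigian and Seppäläinen [EJS].
- Estimates like Lemma 2.4 appear in [BS, GNS, ACH]. Our proof uses Schütz's duality function [Sch].
- Deducing mixing from a difference of currents, as in Proposition 4.3, is the idea of [GNS, FS]. Deducing coalescence from two-species stationary measures is familiar from last passage percolation [SeS].
- Section 6 uses the Gärtner transform [Ga, CS], Mueller's positivity argument [Mu], and the martingale approach to coalescence of [La, LL].

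### 1.3. Overview of the proof

For Theorem 1.1, we pair a height function $f$ with an independent stationary height function $g$, and set $\Phi(f)=\mathbb E\min_x(f(x)+g(x))$. By duality, the mean of $\Phi$ grows at the same speed from every initial condition, up to an error $o(\sqrt N)$. Moreover, the minimum falls into any given macroscopic interval with positive probability. Hence raising $f$ by $\sqrt N$ on such an interval has a permanent effect of order $\sqrt N$.

We use this fact twice. First, we repeatedly raise the height function on either side of a second class particle. This produces a Lyapunov function of size $\mathcal O(\sqrt N)$ which gains order $\sqrt N$ in every time step $T$ until the particle exits. Theorem 1.3 follows, and with it a bound of order $T\log N$ on the mixing time.

To remove the logarithm, we show that the processes started from the empty and the full configuration soon agree on a macroscopic interval. This follows by comparison with the stationary two-species ASEP on $\mathbb Z$, whose second class particles cluster. We then raise the height function on this interval. With positive probability the increase spreads over the whole segment, and it pushes all second class particles out.

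For $\kappa=\frac12$, the errors in this argument are too large. Instead, moment bounds for the Gärtner transform reduce the number of second class particles to a small multiple of $\sqrt N$. We then switch to a coupling in which the remaining distance is a martingale, and show that it hits zero in time $\mathcal O(N^2)$.

### 1.4. Outline of the paper

Section 2 collects preliminaries. Section 3 contains the current estimates and the duality, and Section 4 compares different boundary conditions. The upper bounds are proved in Sections 5 and 6, and the lower bounds in Section 7.

### 1.5. Notation

All statements are for $N$ large enough. The constants $c_0,C_0>0$ may change from line to line. They may depend on $R$ and on fixed parameters such as $r,p,\zeta$, but not on $N$ or on the parameter $K$ introduced in Section 3. We write $|\eta|$ for the number of particles, $\|f\|$ for the supremum norm, $\operatorname{osc}f=\max f-\min f$, and $\mathrm{Ber}(\rho)$ for the Bernoulli product measure.

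## 2. Preliminaries

### 2.1. Height functions and the basic coupling

A **height function** of $\eta$ is a map $f:\{0,\dots,N\}\to\mathbb Z$ with $f(x)-f(x-1)=1-2\eta(x)$. Each point $x$ carries an up clock and a down clock. Their rates are $(\alpha,\gamma)$ at $0$, $(1,q)$ in the interior, and $(\beta,\delta)$ at $N$. An up ring replaces $f(x)$ by $\min_{y\sim x}f(y)+1$, and a down ring replaces it by $\max_{y\sim x}f(y)-1$. This yields the open ASEP. The ASEP on $\mathbb Z$ is constructed in the same way.

Under the **basic coupling**, all processes use the same clocks. If two rates differ, the slower clock is a thinning of the faster one. The following facts are standard.

**(M1)** If $f_0\le g_0$, then $f_t\le g_t$. This remains true if $g$ has faster up clocks or slower down clocks. For equal rates, $\|f_t-g_t\|\le\|f_0-g_0\|$.

**(M2)** If $\eta_0\le\xi_0$ componentwise, then $\eta_t\le\xi_t$. This remains true if $\xi$ has larger $\alpha,\delta$ or smaller $\beta,\gamma$.

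Let $\eta^{\mathbf 0}_t$ and $\eta^{\mathbf 1}_t$ start from the empty and the full configuration, and set $\mathcal D_t=|\eta^{\mathbf 1}_t|-|\eta^{\mathbf 0}_t|$. Then $\mathcal D_t$ is non-increasing, and any two copies of the process satisfy
$$\operatorname{osc}(f_t-g_t)\le2\mathcal D_t.\tag{2.1}$$

The reflection $f(x)\mapsto f(N-x)$ exchanges the two boundaries, as well as particles and holes. It preserves our assumptions, and we refer to it as **symmetry**. A height function $g$ with law $\mu$ is normalized by $g(0)=0$, unless stated otherwise. The **stationary current** $J$ then satisfies $\mathbb E g_t(0)=2Jt$.

We write $f^{a\to}$ for the height function which equals $f$ to the left of $a$ and equals $f(a)+x-a$ for $x\ge a$. Similarly, $f^{\leftarrow a}$ equals $f$ to the right of $a$ and equals $f(a)+a-x$ for $x\le a$. Both lie above $f$. The first empties all sites $x>a$, and the second fills all sites $x\le a$.

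### 2.2. Stationary distributions

**Lemma 2.1.** *The following holds for every open ASEP.*

*(a) If $AC>0$, $\eta_0\sim\mathrm{Ber}(\rho_{\mathsf R})$ and $f_0(0)=0$, then $\mathbb E\big[(AC)^{f_t(0)/2}\big]=e^{\epsilon(\rho_{\mathsf R}-\rho_{\mathsf L})t}$.*

*(b) Under $\mu$, the probability that a site is occupied, given all other sites, lies between $\rho_{\mathsf L}$ and $\rho_{\mathsf R}$.*

*(c) If $AC\le1$, and if $f\le g$ agree at $0$ and $N$, then $\mu(f)\ge\mu(g)$.*

*Proof.* By continuity in $\gamma,\delta$, we may assume $AC>0$. On height functions with $f(0)$ even, set
$$m(f)=C^{-f(0)/2}A^{-f(N)/2}=(AC)^{-f(0)/2}A^{|\eta|-N/2}.$$
Reversing the jump rates with respect to $m$ gives a process with up rates $\gamma/C,\,q,\,\delta/A$ and down rates $\alpha C,\,1,\,\beta A$. We compute by how much its total jump rate exceeds that of the original process. The interior contributes $\epsilon(\eta(N)-\eta(1))$. Since $(\alpha C-\gamma)(1+C)=\epsilon C$, the left boundary contributes $\epsilon(\eta(1)-\rho_{\mathsf L})$. Likewise, the right boundary contributes $\epsilon(\rho_{\mathsf R}-\eta(N))$.

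The sum is the constant $\Lambda=\epsilon(\rho_{\mathsf R}-\rho_{\mathsf L})$. Hence the two semigroups satisfy
$$m(f)P_t(f,g)=e^{\Lambda t}m(g)P^\dagger_t(g,f).$$
Summing over all $f$ and over all $g$ with $g(0)=0$, and using shift invariance, gives (a).

Multiplying by $(AC)^{f(0)/2}$ and summing over $f$ shows that the law of $\eta_t$, started from $\mathrm{Ber}(\rho_{\mathsf R})$, is proportional to $m(g)\,\mathbb E^\dagger_g[(AC)^{g_t(0)/2}]$. Apply (M1) to the reversed process and let $t\to\infty$. Then $\mu/m$ is non-increasing in the height function if $AC\le1$, and non-decreasing otherwise. This gives (c).

Finally, adding a particle at $x$ turns $f$ into $f-2\cdot\mathbb 1_{[x,N]}$, which lies between $f-2$ and $f$. This multiplies $m$ by $A$, and $\mu/m$ by a number between $1$ and $1/(AC)$. So it multiplies $\mu$ by a number between $A$ and $1/C$, which is (b). ∎

We quote two known results. Write $(x_1,\dots,x_j)_\infty=\prod_i\prod_{n\ge0}(1-x_iq^n)$.

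**Proposition 2.2** ([USW]; [BW, Theorem 1]). *Let $A=0$, $C\neq1$ and $qC<1$. For $\tau$ near $0$, set $b=Be^\tau$, $c=Ce^{-\tau}$, $d=De^{-\tau}$, and*
$$H(z)=\frac{(q,bc,bd,cd,qz^2,qz^{-2})_\infty}{(bz,b/z,qcz,qc/z,dz,d/z)_\infty},$$
$$\begin{aligned}\mathcal Z_n(\tau)={}&\frac1{2\pi}\int_0^\pi(2\cosh\tau+2\cos\phi)^n\,\frac{|1-e^{2i\phi}|^2}{|1-ce^{i\phi}|^2}\,H(e^{i\phi})\,d\phi\\&+\mathbb 1_{\{c>1\}}(1-c^{-2})H(c)\,(2\cosh\tau+c+c^{-1})^n.\end{aligned}$$
*Then $\mathbb E_\mu[e^{\tau(2|\eta|-N)}]=\mathcal Z_N(\tau)/\mathcal Z_N(0)$ and $J=\epsilon\,\mathcal Z_{N-1}(0)/\mathcal Z_N(0)$.*

The two terms of $\mathcal Z_n$ come from the density and the atom of an Askey–Wilson measure.

**Proposition 2.3** ([Ma, Section 3]). *Let $0<\rho_-<\rho_+<1$. Consider a stationary queue indexed by $\mathbb Z$, read from right to left, with independent $\mathrm{Ber}(\rho_-)$ arrivals and $\mathrm{Ber}(\rho_+)$ services. A service without a simultaneous arrival is unused with probability $q^n$, where $n$ is the queue length. Every other service is a departure. Then the departures $\sigma^-$ have law $\mathrm{Ber}(\rho_-)$. Together with the services $\sigma^+\ge\sigma^-$, they are stationary for the basic coupling of two ASEPs on $\mathbb Z$.*

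### 2.3. The order of second class particles

**Lemma 2.4.** *Let $f,f^{\mathsf r},f^{\mathsf l}$ be height functions, on the segment or on $\mathbb Z$. Suppose that for some point $a$:*

- *$f^{\mathsf r}-f$ is non-decreasing and vanishes for $x\le a$;*
- *$f^{\mathsf l}-f$ is non-increasing and vanishes for $x\ge a$.*

*Let $n$ be the number of sites where the configurations of $f^{\mathsf r}$ and $f^{\mathsf l}$ differ, and run all three with the same clocks. For all $t\ge0$ and $k\in\mathbb N$, the following holds with probability at least $1-2nq^k$: at every $x$, if one of $f^{\mathsf r}_t(x)-f_t(x)$ and $f^{\mathsf l}_t(x)-f_t(x)$ is at least $2k$, then the other is zero.*

*Proof.* The configurations satisfy $\eta^{\mathsf r}\le\eta\le\eta^{\mathsf l}$. Call the particles of $\eta-\eta^{\mathsf r}$ type 2, and those of $\eta^{\mathsf l}-\eta$ type 3. Record their types from left to right in a word $w$ of length $n$. A particle which has exited keeps its place at its end of the word. Then $f^{\mathsf r}_t(x)-f_t(x)$ is twice the number of type 2 particles to the left of $x$, and $f^{\mathsf l}_t(x)-f_t(x)$ is twice the number of type 3 particles to the right of $x$.

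Realize the two clocks of each edge as one clock of rate $1+q$ with independent coins. Condition on the ring times and on the evolution of $(\eta^{\mathsf r},\eta^{\mathsf l})$. A ring between two of the $n$ particles does not affect this pair, so the coins of these rings remain independent. If such a ring involves different letters $w_j,w_{j+1}$, it orders them as $(3,2)$ with probability $1/(1+q)$, and as $(2,3)$ otherwise.

Let $G_j=\mathbb 1_{\{w_j=3\}}\,q^{-\#\{i<j:\,w_i=2\}}$. After a ring between the letters $j$ and $j+1$, both $G_j$ and $G_{j+1}$ have conditional mean $(G_j+qG_{j+1})/(1+q)$. The other $G_i$ are unchanged. Initially $G_j\le1$, so $\mathbb EG_j\le1$ at all times. Thus, with probability at least $1-nq^k$, no type 3 particle has $k$ type 2 particles to its left. The mirrored statement follows by symmetry. ∎

## 3. Current estimates and self-duality

In Sections 3 to 5, we work under the assumptions of Theorem 1.1 and set
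$$k:=\lceil100R\epsilon^{-1}\log N\rceil.$$
Then $k=o(\sqrt N)$, $q^k\le N^{-100}$ and $T\le N^2$. We use two auxiliary systems with the same $q$.

- The **fast system** $\mathsf F$ has $\alpha=\beta=R$ and $\gamma=\delta=0$. It satisfies (1.1).
- For a constant $K\ge R$, let $\rho_K=\frac12-KN^{-1/2}$. The **low density system** $\mathsf L_K$ has the right boundary of $\mathsf F$, the original $\gamma$, and entry rate $\alpha_K=\epsilon\rho_K+\gamma\rho_K/(1-\rho_K)$. Its left effective density is $\rho_K$.

By (1.1), we have $\alpha_K\le\alpha_R\le\alpha$. We also set $v_K=2\epsilon\rho_K(1-\rho_K)=\epsilon/2-2\epsilon K^2/N$.

### 3.1. Stationary estimates

**Lemma 3.1.** *Let $g$ be a stationary height function.*

*(a) For $\mathsf F$, we have $2J\le\epsilon/2+C_0\epsilon/N$.*

*(b) For $\mathsf L_K$, we have $2J\le v_K+C_0\epsilon/N$ and $\mathbb E\operatorname{osc}g\le C_0K\sqrt N$.*

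*(c) For every system satisfying (1.1), we have $\mathbb E\operatorname{osc}g\le C_0\sqrt N$.*

*Proof.* Proposition 2.2 applies to $\mathsf F$ and $\mathsf L_K$. Since $\alpha(1+C)(1+D)=\beta(1+A)(1+B)=\epsilon$, both systems satisfy $|B|,|D|\le1-c_0\epsilon$ and $C\le1+o(\epsilon)$.

Take $\tau=0$, and let $|z|=1$ or $1\le z\le C$. Every argument $x$ of a Pochhammer symbol in $H$ then satisfies $|x|\le1-c_0\epsilon$, so that
$$|x\,\partial_x\log(x)_\infty|\le\sum_{j\ge1}(e^{c_0\epsilon j}-1)^{-1}\le C_0\epsilon^{-1}\log(2/\epsilon)=o(\sqrt N).$$
Hence the derivatives of $\log H$ in $\tau$ and in $\log z$ are $o(\sqrt N)$. In particular, $H(e^{i\phi})/H(1)$ lies between $e^{-\sqrt N\phi}$ and $e^{\sqrt N\phi}$. For $\mathsf L_K$, we also get $H(C)\ge H(1)/2$.

Let $\rho=\frac12$ for $\mathsf F$ and $\rho=\rho_K$ for $\mathsf L_K$. In the second case $2+C+C^{-1}=1/(\rho(1-\rho))$, so the atom cancels in $\mathcal Z_{N-1}(0)-\rho(1-\rho)\mathcal Z_N(0)$. Using $2+2\cos\phi\le4e^{-\phi^2/4}$, we obtain
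$$\frac J\epsilon-\rho(1-\rho)\le\frac{C_04^NH(1)}{\mathcal Z_N(0)}\int_0^\pi e^{-(N-1)\phi^2/4+\sqrt N\phi}\big(\phi^2+(1-2\rho)^2\big)\frac{|1-e^{2i\phi}|^2}{|1-Ce^{i\phi}|^2}\,d\phi.$$

For $\mathsf F$, we have $C=0$ and the integral is at most $C_0N^{-5/2}$. Restricting to $\phi\le N^{-1/2}$ gives $\mathcal Z_N(0)\ge c_04^NH(1)N^{-3/2}$. This proves (a).

For $\mathsf L_K$, the last fraction is at most $4$, so the integral is at most $C_0K^2N^{-3/2}$. The atom gives $\mathcal Z_N(0)\ge c_04^NH(1)KN^{-1/2}e^{4K^2}$. This proves the first claim in (b).

Next, differentiate $\mathcal Z_N$ at $\tau=0$ for $\mathsf L_K$. The $N$th power has logarithmic derivative $0$ in the integral and $-2K\sqrt N$ in the atom. All other factors have logarithmic derivative $\mathcal O(\sqrt N)$, as $C-1\ge N^{-1/2}$. Thus $N/2-\mathbb E|\eta|\le C_0K\sqrt N$. By Lemma 2.1(b), we can couple $\eta$ below a $\mathrm{Ber}(\frac12)$ configuration. The two then differ at no more than $C_0K\sqrt N$ sites on average, which gives the second claim in (b).

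For (c), the function $\max_{x\le y}(g(y)-g(x))$ is non-increasing in $\eta$. By (M2), its mean is at most its mean for $\mathsf L_R$. The function $\max_{x\le y}(g(x)-g(y))$ is handled by symmetry. ∎

### 3.2. Self-duality of the height function

For a height function $f$, define
$$\Phi(f):=\mathbb E\Big[\min_x\big(f(x)+g(x)\big)\Big],\qquad g\sim\mu.$$
The map $\Phi$ is monotone and commutes with adding constants.

**Proposition 3.2.** *For every $f_0$ and all $t\ge0$, we have $\;|\mathbb E\Phi(f_t)-\Phi(f_0)-2Jt|\le C_0k$.*

*Proof. Step 1: boundary weights.* Let $s=\gamma/\alpha$. From $\alpha\ge\alpha_R$ we get $\alpha-\gamma\ge\epsilon/4$, and hence $s\le1-\epsilon/(4R)$. Set $\omega_n=\sqrt{1-q^n}$. Define $u$ by $u(-1)=0$, $u(0)>0$ and
$$\omega_{n+1}u(n+1)=(1-s)u(n)+s\,\omega_nu(n-1),\qquad n\ge0.\tag{3.1}$$
The sequence $w_n=\omega_{n+1}(u(n+1)+su(n))$ satisfies
$$w_n-w_{n-1}=(1-s+s\omega_{n+1}-\omega_n)\,u(n)\in[0,(1-\omega_n)u(n)].$$
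For $n\ge1$ we have $u(n)\le w_{n-1}/\omega_n$, and thus $w_{n-1}\le w_n\le w_{n-1}/\omega_n$. So $w_n$ increases to a finite limit. We choose $u(0)$ such that this limit is $1+s$. Since also $w_0\ge\omega_1u(0)$, we get
$$0\le u(n)\le2/\omega_{n\vee1}\le2\epsilon^{-1/2}.\tag{3.2}$$
For $n\ge k/2-1$, the same bounds give $|u(n+1)+su(n)-(1+s)|\le C_0q^n/\epsilon$. Hence $|u(n+1)-1|\le s|u(n)-1|+C_0q^n/\epsilon$. Iterating from $\lfloor n/2\rfloor$ to $n$ yields
$$|u(n)-1|\le C_0\epsilon^{-2}e^{-\epsilon n/(8R)},\qquad n\ge k.\tag{3.3}$$
Define $\tilde u$ in the same way from $\delta/\beta$.

*Step 2: exact duality.* Let $f,g$ be height functions with $f+g$ even, and set $d=(f+g)/2$. Put $W(d)=0$ if $\min d<0$, and otherwise
$$W(d)=u(d(0))\,\tilde u(d(N))\prod_{x:\,d(x)\ne d(x-1)}\omega_{d(x)\vee d(x-1)}.$$
Let $\mathcal L_f$ and $\mathcal L_g$ be the generator acting on $f$ and on $g$. We claim that $\mathcal L_fW=\mathcal L_gW$, and check this for the clocks at each point $x$. If $f$ and $g$ have the same increments next to $x$, both sides are identical. Three cases remain.

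- The point $x$ is interior, and at most one of $f,g$ has a local extremum there. A move then only exchanges a flat and a non-flat step of $d$, and $W$ does not change.
- The point $x$ is interior, one function has a local minimum and the other a local maximum. Then $d$ has a constant value $n$ on $\{x-1,x,x+1\}$. The up move has rate $1$ and multiplies $W$ by $1-q^{n+1}$. The down move has rate $q$ and multiplies $W$ by $1-q^n$. Both contribute $-q^{n+1}W$.
- The point is $x=0$, and the first increments differ. Then $d(0)=d(1)=n$, and we need
$$\alpha\big(\omega_{n+1}u(n+1)-u(n)\big)=\gamma\big(\omega_nu(n-1)-u(n)\big).$$
This is (3.1). The point $x=N$ is symmetric.

In the last two cases, all terms vanish if $n<0$.

*Step 3: summing over shifts.* Let
$$X(d)=\sum_{j\in\mathbb Z}\big(W(d+j)-\mathbb 1_{\{j\ge0\}}\big)=\min d+\sum_{n\ge0}\big(W(d-\min d+n)-1\big).$$
By (3.3), the terms with $n\ge k$ contribute $o(1)$. By (3.2), for $n<k$ the weight is at most $4/(1-q^{n\vee1})\le4+4/(\epsilon(n\vee1))$. Hence $|X(d)-\min d|\le C_0k$.

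We have $\mathcal L_fX=\mathcal L_gX$. The two generators commute and have bounded rates, and $X$ grows linearly. Therefore $e^{t\mathcal L_f}X=e^{t\mathcal L_g}X$, and so
$$\big|\mathbb E\min(f_t+g_0)-\mathbb E\min(f_0+g_t)\big|\le C_0k.$$
This bound is invariant under shifts, so the parity of $f_0+g_0$ plays no role. Now take $g_0\sim\mu$. Then $g_t-g_t(0)\sim\mu$ and $\mathbb Eg_t(0)=2Jt$, and the claim follows. ∎

The next lemma says that $\Phi$ is strictly monotone on the scale $\sqrt N$.

**Lemma 3.3.** *Fix $r,\zeta>0$. Let $f\le f'$ with $\operatorname{osc}f'\le r\sqrt N$. Suppose that $f'\ge f+\sqrt N$ on an interval $I$ of length at least $\zeta N$. Then $\Phi(f')-\Phi(f)\ge c_0\sqrt N$.*

*Proof.* Let $x$ be a midpoint of $I$. Let $\mathcal W$ be the event that $g(x)<g(y)-r\sqrt N$ for all $y$ outside the interior of $I$. On $\mathcal W$, the minimum of $f'+g$ is attained in $I$, and so it exceeds $\min(f+g)$ by at least $\sqrt N$. It thus suffices to show that $\mu(\mathcal W)\ge c_0$.

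Suppose that $AC\le1$, and condition on $g$ outside the interior of $I$. By Lemma 3.1(c), these values lie within $C_0\sqrt N$ of each other with probability at least $\frac12$. By Lemma 2.1(c), the conditional law on $I$ has a non-increasing density with respect to a simple random walk bridge. By the FKG inequality, it is stochastically below this bridge. At $x$, the bridge lies more than $(r+C_0)\sqrt N$ below its endpoints with probability at least $c_0$.

Suppose that $AC>1$. Then $\rho_{\mathsf L}<\rho_{\mathsf R}$, so both are within $RN^{-1/2}$ of $\frac12$. Let $\nu$ be the product measure with density $\frac12+MN^{-1/2}$ on the left half of $I$, density $\frac12-MN^{-1/2}$ on the right half, and density $\frac12$ elsewhere. For a large constant $M$, we have $\nu(\mathcal W)\ge\frac12$. Revealing the sites one by one and using Lemma 2.1(b) gives $\sum_\eta\nu(\eta)^2/\mu(\eta)\le(1+C_0/N)^N$. The Cauchy–Schwarz inequality now yields $\mu(\mathcal W)\ge c_0$. ∎

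### 3.3. Fluctuations of the current

Let $(e_t)$ be the fast system started from the empty configuration, with $e_0(x)=x$.

**Lemma 3.4.** *Let $t\le T$.*

*(a) The stationary system $\mathsf L_K$ satisfies $\mathbb E\|g_t-v_Kt\|\le C_0K\sqrt N$.*

*(b) We have $\mathbb E|e_t(0)-\epsilon t/2|\le C_0\sqrt N$. The ASEP $(h_t)$ on $\mathbb Z$, started from $\mathrm{Ber}(\frac12)$ with $h_0(0)=0$, satisfies $\mathbb E|h_t(N)-\epsilon t/2|\le C_0\sqrt N$.*

*(c) Fix $r,p>0$. For every sufficiently small $\theta>0$, with probability at least $1-p$,*
$$e_{\theta T}(y)-e_{\theta T}(0)\ge r\sqrt N\qquad\text{for all }y\ge N/3.$$

*Proof.* Decrease the exit rate of $\mathsf L_K$ at site $N$ to $\epsilon(1-\rho_{K+1})$, so that $\rho_{\mathsf R}=\rho_{K+1}$. Let $(\tilde g_t)$ be this system, started from $\mathrm{Ber}(\rho_{K+1})$ with $\tilde g_0(0)=0$. Its parameters satisfy $AC=e^{-\vartheta}$, where
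$$\frac4{\sqrt N}\le\vartheta=\int_{\rho_{K+1}}^{\rho_K}\frac{d\rho}{\rho(1-\rho)}\le\frac{2\epsilon}{v_{K+1}\sqrt N}.$$
Lemma 2.1(a) and Markov's inequality give $\mathbb P(\tilde g_t(0)\le v_{K+1}t-z\sqrt N)\le e^{-2z}$ for $z\ge0$. Moreover, the configuration stays stochastically below $\mathrm{Ber}(\rho_K)$, by (M2) and Lemma 2.1(b) for the exit rate $\epsilon(1-\rho_K)$. Hence for all $y$,
$$\mathbb E\big(v_{K+1}t+2KyN^{-1/2}-\tilde g_t(y)\big)_+\le C_0\sqrt N.\tag{3.4}$$

(a) By (M1), we have $g_t\ge\tilde g_t-\|g_0-\tilde g_0\|$. So (3.4) and Lemma 3.1(b) give $\mathbb E(v_Kt-g_t(0))_+\le C_0K\sqrt N$. Lemma 3.1(b) also gives $\mathbb Eg_t(0)\le v_Kt+C_0\sqrt N$ and bounds $\mathbb E\operatorname{osc}g_t$. Together, these prove (a).

(b) Since $e_t\ge\tilde g_t$, (3.4) with $K=R$ gives $\mathbb E(\epsilon t/2-e_t(0))_+\le C_0\sqrt N$. Now let $(g_t)$ be a stationary copy of $\mathsf F$. By (M2), the function $e_t-g_t$ is non-decreasing. Thus
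$$e_t(x)\le e_t(y)+\operatorname{osc}g_t\qquad\text{for }x\le y.\tag{3.5}$$
Apply Proposition 3.2 to $\mathsf F$, noting that $\Phi(e_0)=0$. With (3.5) and Lemma 3.1,
$$\mathbb Ee_t(0)\le\mathbb E\Phi(e_t)+C_0\sqrt N\le\epsilon t/2+C_0\sqrt N.$$
This proves the first bound. The second follows from $h_t(0)\le e_t(0)$, $\mathbb Eh_t(0)=\epsilon t/2$ and $\mathbb E|h_t(N)-h_t(0)|\le\sqrt N$.

(c) Take $t=\theta T$ and $K=\theta^{-1/2}$, so that $v_{K+1}t\ge\epsilon t/2-8\sqrt N$. For $y=\lceil N/3\rceil$, (3.4) and (b) give
$$\mathbb E\big(\tfrac23K\sqrt N-e_t(y)+e_t(0)\big)_+\le C_0\sqrt N.$$
Since $K\to\infty$ as $\theta\to0$, we conclude by (3.5) and Markov's inequality. ∎

## 4. Comparison of boundary conditions

### 4.1. Slowing down the boundaries

Let $\mathsf S$ be an open ASEP with boundary rates at most $R$. A **slowed copy** of $\mathsf S$ is a height process $(f'_t)$ which follows the clocks of $\mathsf S$, and which may in addition be lowered by $2$ at $0$ or at $N$. Such a lowering may only occur at a ring of a Poisson clock of rate at most $4R$, and the decision may only depend on the past. This clock may share rings with $\mathsf S$, in which case the lowering follows the update.

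The original system is a slowed copy of $\mathsf F$, and so is the restriction to $\{0,\dots,N\}$ of any ASEP on $\mathbb Z$. The system $\mathsf L_K$ is a slowed copy of $\mathsf L_R$ which is never lowered at $N$.

**Lemma 4.1.** *Let $(f'_t)$ be a slowed copy of $\mathsf S$, with configurations $\eta'_t$. Let $f_t$, $\eta^{\mathbf 0}_t$ and $\eta^{\mathbf 1}_t$ evolve according to $\mathsf S$, with $f_0=f'_0$. Fix $t\le T$. With probability $1-o(1)$, we have $f_t(y)=f'_t(y)$ for all $y$ such that*
$$\sum_{x\le y}\big(\eta'_t(x)-\eta^{\mathbf 0}_t(x)\big)\ge k\qquad\text{and}\qquad\sum_{x>y}\big(\eta^{\mathbf 1}_t(x)-\eta'_t(x)\big)\ge k.\tag{4.1}$$
*If $f'$ is never lowered at $N$, the first condition suffices.*

*Proof.* Let $s_1<\dots<s_m\le t$ be the times of the lowerings. Let $f^i$ be the process which performs only the first $i$ of them, with configurations $\eta^i$. Then $f=f^0\ge f^1\ge\dots\ge f^m=f'$.

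Suppose that the $i$th lowering is at $0$. At time $s_i$, apply Lemma 2.4 to $f^i$, with $a=1$, $f^{\mathsf l}=f^{i-1}$ and $f^{\mathsf r}=(f^i)^{1\to}$. The configuration of $f^{\mathsf r}$ is empty at time $s_i$, so it lies below $\eta^{\mathbf 0}_t$ at time $t$. Hence, except with probability $2Nq^k$, for all $y$,
$$\sum_{x\le y}\big(\eta^i_t(x)-\eta^{\mathbf 0}_t(x)\big)\ge k\quad\Longrightarrow\quad f^{i-1}_t(y)=f^i_t(y).$$
The mirrored statement holds for lowerings at $N$. By the strong Markov property, all these implications hold except with probability $8RtNq^k=o(1)$.

Let $y$ satisfy (4.1). We show $f^i_t(y)=f'_t(y)$ by downward induction on $i$. Suppose it holds for $i$. Since $f^i_t\ge f'_t$ at $0$ and at $N$, the configuration $\eta^i_t$ has at least as many particles as $\eta'_t$ in $[1,y]$, and at most as many in $(y,N]$. So $\eta^i_t$ also satisfies (4.1), and the claim holds for $i-1$. ∎

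**Corollary 4.2.** *Fix $r,p>0$. For every sufficiently small $\theta>0$, the following holds at time $t=\theta T$. For every slowed copy $f'$ of $\mathsf F$, and the copy $f$ of $\mathsf F$ with $f_0=f'_0$,*
$$\mathbb P\big(\operatorname{osc}f'_t\le r\sqrt N\text{ and }f'_t(y)\ne f_t(y)\text{ for some }y\in[N/3,2N/3]\big)\le p.$$

*Proof.* Twice the first sum in (4.1) equals $(e_t(y)-e_t(0))-(f'_t(y)-f'_t(0))$. Apply Lemma 3.4(c) with $r+1$, and use symmetry for the second sum. ∎

### 4.2. Regularity from arbitrary initial conditions

**Proposition 4.3.** *For all $\theta\in(0,1]$ and $p>0$, there is $r$ such that, with probability at least $1-p$, we have $\operatorname{osc}f_{\theta T}\le r\sqrt N$ simultaneously for all initial conditions $f_0$.*

*Proof.* Let $t=\theta T$. Apply Lemma 4.1 with $\mathsf S=\mathsf L_R$, and with $f'$ a stationary copy of $\mathsf L_K$. Comparing $f$ to a stationary copy of $\mathsf L_R$ by (M1), Lemmas 3.1(b) and 3.4(a) give
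$$\mathbb E\big|f_t(N)-f'_t(N)-2\theta(K^2-R^2)\sqrt N\big|\le C_0K\sqrt N.$$
For large $K$, we thus have $f_t(N)\ne f'_t(N)$ with probability at least $1-p/8$. In this case Lemma 4.1 with $y=N$ shows that $\mathsf L_R$, started empty, has more than $|\eta'_t|-k$ particles at time $t$. By (M2), so does the original system.

By Lemma 3.1(b), there is therefore $r'$ such that the original system satisfies $|\eta^{\mathbf 0}_t|\ge N/2-r'\sqrt N$ with probability at least $1-p/4$. By symmetry, $\mathcal D_t\le2r'\sqrt N$ with probability at least $1-p/2$. We conclude by (2.1) with a stationary $g$, and Lemma 3.1(c). ∎

### 4.3. From the open ASEP to the ASEP on $\mathbb Z$

**Proposition 4.4.** *For every $r>0$ there are $\theta,\zeta\in(0,1)$ with the following property. Two copies of the open ASEP, started from height functions with oscillation at most $r\sqrt N$, agree at time $\theta T$ on an interval of at least $\zeta N$ sites with probability at least $\frac12$.*

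*Proof.* We exclude a fixed number of events. Each has probability at most a small absolute constant $p$, and we call their complements *likely*. Write $t=\theta T$ and $\mathcal I=[N/3,2N/3]$.

*Step 1: passing to $\mathbb Z$.* Let $f_0$ be one of the two initial conditions, and let $\eta_t$ be its configuration at time $t$. Extend $f_0$ to a height function $\bar f_0$ on $\mathbb Z$ by independent $\mathrm{Ber}(\frac12)$ sites. Let $(\bar f_t)$ be the ASEP on $\mathbb Z$, and let $(f^{\mathsf F}_t)$ be the fast system started from $f_0$.

Compare $f$ and $\bar f$ to stationary processes by (M1). For some $r_1$ not depending on $\theta$, it is likely that $f_t$ and $\bar f_t$ have oscillation at most $r_1\sqrt N$ on $[0,N]$. Choose $\theta$ by Corollary 4.2. It is then likely that $f_t=f^{\mathsf F}_t=\bar f_t$ on $\mathcal I$.

Let $(\hat f_t)$ be the ASEP on $\mathbb Z$ started from $(\bar f_0)^{\leftarrow0}$, with configurations $\hat\eta_t$. On $[0,N]$, it lies between $\bar f_t$ and $f^{\mathsf F}_t$. So we also have $\hat f_t=f_t$ on $\mathcal I$.

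*Step 2: a stationary sandwich.* Let $(\sigma^-_t,\sigma^+_t)$ be the stationary pair from Proposition 2.3 with $\rho_\pm=\frac12\pm KN^{-1/2}$. We claim that for large $K$, it is likely that
$$\sigma^-_t\le\eta_t\le\sigma^+_t\qquad\text{on }[N/3+1,2N/3].\tag{4.2}$$
By symmetry, it suffices to prove the first inequality. Let $h^-_t$ be the height function of $\sigma^-_t$, with $h^-_0(0)=0$. Let $h^{\mathsf r}$ and $h^{\mathsf l}$ start from $(h^-_0)^{0\to}$ and $(h^-_0)^{\leftarrow0}$.

We can couple $h^{\mathsf l}_0$ above a $\mathrm{Ber}(\frac12)$ height function which vanishes at $0$. By Lemma 3.4(b), it is likely that
$$h^{\mathsf l}_t(N)\ge\epsilon t/2-C_0\sqrt N.$$
On the other hand, $h^-$ lies below the fast system on $[-N,N]$ started from $h^-_0(-N)+x+N$. Apply Lemma 3.4(b) and Proposition 4.3 to this system of length $2N$. For some $r_2$ not depending on $K$, it is likely that
$$h^-_t(N)\le h^-_0(-N)+\epsilon t/2+r_2\sqrt N\qquad\text{and}\qquad h^-_0(-N)\le(r_2-2K)\sqrt N.$$
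For large $K$, we conclude that $h^{\mathsf l}_t(N)-h^-_t(N)\ge2k$.

We now apply Lemma 2.4. To make $n$ finite, we first restore the configurations of $h^{\mathsf r}_0$ and $h^{\mathsf l}_0$ to $\sigma^-_0$ outside $[-N^3,N^3]$. With probability $1-o(1)$, this does not affect the heights on $[0,N]$ before time $N^2$, by a Poisson tail bound. We obtain $h^{\mathsf r}_t(N)=h^-_t(N)$.

Since $h^{\mathsf r}_t-h^-_t$ is non-negative and non-decreasing, it vanishes on $[0,N]$. The configuration of $h^{\mathsf r}$ starts below $\hat\eta_0$. Hence $\sigma^-_t\le\hat\eta_t$ on $[1,N]$, and Step 1 gives (4.2).

*Step 3: a gap between second class particles.* Let $\ell=\lceil\zeta N\rceil$, and fix $\ell$ consecutive sites in the middle of $\mathcal I$. It remains to show that for small $\zeta$, they likely contain no unused service.

Let $n_0$ be the queue length on entering these sites. By detailed balance, its law is proportional to $\varrho^n/\prod_{j\le n}(1-q^j)$, where $\varrho=(\rho_-/\rho_+)^2$. This dominates a geometric law, so
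$$\mathbb P(n_0<j)\le1-\varrho^j\le8KjN^{-1/2}.$$
Let $\Xi\ge0$ be the running maximum of services minus arrivals over the $\ell$ sites. It is independent of $n_0$, and $\mathbb E\Xi\le C_0\sqrt\ell+2K\ell N^{-1/2}$. The queue length stays at least $n_0-\Xi$. So the probability of an unused service is at most
$$8K(k+\mathbb E\Xi)N^{-1/2}+\ell q^k\le C_0K^2\sqrt\zeta+o(1).$$
Choosing $\zeta$ small finishes the proof. ∎

## 5. Upper bound on the mixing time for $\kappa<\frac12$

### 5.1. Exit time of second class particles

*Proof of Theorem 1.3 under the assumptions of Theorem 1.1.* Let $Q_t$ be the position of the second class particle. Before it exits, the two height functions are $f_t$ and $f^+_t=f_t-2\cdot\mathbb 1_{[Q_t,N]}$.

By Proposition 4.3, fix $r$ such that the following event $\mathcal G$ has probability at least $\frac12$: at time $T$, all copies of the process have oscillation at most $r\sqrt N$. Let $n=\lceil(r+1)\sqrt N\rceil$. For $t<\tau_{\rm exit}$, set
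$$U_t=\Phi\big(f_t^{Q_t\to}\wedge(f_t+2n)\big)-\Phi(f_t),\qquad V_t=\Phi\big((f^+_t)^{\leftarrow Q_t-1}\wedge(f^+_t+2n)\big)-\Phi(f^+_t).$$
Both lie in $[0,2n]$, and symmetry exchanges them.

Let $(w_t)$ be the process started from $f_0^{Q_0\to}\wedge(f_0+2n)$, and set $U'=\Phi(w_T)-\Phi(f_T)\in[0,2n]$. By Proposition 3.2,
$$\mathbb EU'\ge U_0-C_0k.\tag{5.1}$$

Apply Lemma 2.4 with $f^{\mathsf r}=w$ and $f^{\mathsf l}=f^++2$. Except with probability $o(1)$, the event $\tau_{\rm exit}>T$ implies $w_T\le f_T+2k$ on $[0,Q_T]$. Since $w_T$ has slope at most one and $w_T\le f_T+2n$, it follows that
$$w_T\le\hat w:=\big(f_T^{Q_T\to}\wedge(f_T+2n)\big)+2k.$$
In particular, $U_T\ge U'-2k$.

Suppose in addition that $\mathcal G$ holds and $Q_T\le(N+1)/2$. Then $w_T\le f_T+2k+2r\sqrt N$ everywhere, whereas $\hat w=f_T+2n+2k$ on $[2N/3,N]$. Also, $\operatorname{osc}\hat w\le r\sqrt N+2n$. Lemma 3.3 gives a constant $c_1>0$ such that
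$$U_T\ge U'-2k+c_1\sqrt N.$$
Define $V'$ by symmetry. It satisfies the same bounds, with the gain occurring when $Q_T\ge(N+1)/2$.

Now set $\Psi_t=U_t+V_t$ for $t<\tau_{\rm exit}$, and $\Psi_t=4n+c_1\sqrt N$ afterwards. Whether or not the particle has exited, we have with probability $1-o(1)$ that
$$\Psi_T\ge U'+V'-4k+c_1\sqrt N\,\mathbb 1_{\mathcal G}.$$
By (5.1), we get $\mathbb E\Psi_T\ge\Psi_0+c_1\sqrt N/4$ for every initial state. The Markov property then gives
$$\frac{c_1\sqrt N}4\sum_{j\ge0}\mathbb P(\tau_{\rm exit}>jT)\le4n+c_1\sqrt N.$$
Thus $\mathbb E\tau_{\rm exit}\le C_0T$, uniformly in the initial state. The exponential tail follows from Markov's inequality and the Markov property. ∎

Any two configurations can be joined by single flips. Hence the number $\mathrm d(\eta_t,\xi_t)$ of sites where two copies differ satisfies
$$\mathbb E\,\mathrm d(\eta_t,\xi_t)\le2e^{-c_0t/T}\,\mathrm d(\eta_0,\xi_0).\tag{5.2}$$

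### 5.2. Coalescence from an interval of agreement

**Lemma 5.1.** *Fix $r,\zeta>0$. Let $\xi^1\le\xi^2$ be configurations which agree on the sites $a+1,\dots,b$, where $b-a\ge\zeta N$. Suppose that their height functions have oscillation at most $r\sqrt N$. Then they coalesce by time $C_0T$ with probability at least $c_0$.*

*Proof.* Choose height functions $f^1,f^2$ which agree on $[a,b]$, and set $f=f^1\wedge f^2$. Then $f^2-f$ is non-increasing and vanishes for $x\ge a$. Similarly, $f^1-f$ is non-decreasing and vanishes for $x\le b$. With $n=\lceil\sqrt N\rceil$, let
$$w=f^{a\to}\wedge f^{\leftarrow b}\wedge(f+2n).$$
We have $w=f+2n$ on the middle third of $[a,b]$. Lemma 3.3 gives $\Phi(w)-\Phi(f)\ge c_1\sqrt N$ for some constant $c_1>0$. The configurations of $w$ and $f$ differ at no more than $2n$ sites. So Proposition 3.2 and (5.2) give
$$\begin{aligned}\mathbb E\min(w_t-f_t)&\ge\mathbb E\big[\Phi(w_t)-\Phi(f_t)\big]-\mathbb E\operatorname{osc}(w_t-f_t)\\&\ge c_1\sqrt N-C_0k-8ne^{-c_0t/T}.\end{aligned}$$
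If $t$ is a large multiple of $T$, this is at least $c_1\sqrt N/2$. Since $w_t-f_t\le2n$, we have $w_t\ge f_t+2k$ everywhere with probability at least $c_0$.

On this event, the processes started from $f^{a\to}$ and $f^{\leftarrow b}$ also lie above $f_t+2k$. Apply Lemma 2.4 with $(f^{\mathsf r},f^{\mathsf l})=(f^{a\to},f^2)$ and with $(f^{\mathsf r},f^{\mathsf l})=(f^1,f^{\leftarrow b})$. Except with probability $o(1)$, we get $f^2_t=f_t=f^1_t$. ∎

*Proof of the upper bound in Theorem 1.1.* Take $r$ from Proposition 4.3 with $\theta=1$ and $p=\frac18$. Then take $\theta,\zeta$ from Proposition 4.4. We apply Proposition 4.3 on the time intervals $[0,T]$ and $[\theta T,(1+\theta)T]$, and Proposition 4.4 on $[T,(1+\theta)T]$. With probability at least $\frac14$, the pair $\eta^{\mathbf 0},\eta^{\mathbf 1}$ satisfies the assumptions of Lemma 5.1 at time $(1+\theta)T$.

Hence $\mathbb P(\mathcal D_{C_0T}=0)\ge c_0$. Disjoint time intervals give independent attempts. The total variation distance at time $jC_0T$ is therefore at most $(1-c_0)^j$. ∎

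## 6. Upper bound on the mixing time for $\kappa=\frac12$

We now work under the assumptions of Theorem 1.2, and set $S=3N^2\asymp T$.

### 6.1. The Gärtner transform

Let $Z_t(x)=q^{f_t(x)/2}$. Checking the local configurations shows that $Z_t$ has drift $\mathcal AZ_t$, where
$$\mathcal Au(x)=\sqrt q\,\big(u(x-1)+u(x+1)\big)-(1+q)u(x)\qquad\text{for }0<x<N,$$
$$\mathcal Au(0)=a_0u(1)-(\alpha+\gamma)u(0),\qquad a_0=(q\alpha+\gamma)/\sqrt q.$$
The formula at $N$ is symmetric, with a constant $a_N$. The matrix $\mathcal A$ is self-adjoint for the weights $w(0)=\sqrt q/a_0$, $w(N)=\sqrt q/a_N$, and $w=1$ elsewhere. Note that $w\asymp1$.

Let $\psi>0$ be the Perron eigenvector, with $\mathcal A\psi=-\lambda\psi$. Since $e^{\lambda t}\mathbb EZ_t$ converges to a positive multiple of $\psi$, we have
$$\sqrt q\le\psi(x+1)/\psi(x)\le1/\sqrt q.\tag{6.1}$$
Define
$$Y_t=e^{\lambda t}Z_t/\psi,\qquad P_t(x,y)=e^{\lambda t}e^{t\mathcal A}(x,y)\,\psi(y)/\psi(x).$$
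Then $P_t$ is the semigroup of a birth and death chain with rates of order one. It is reversible for the probability measure $\pi\propto w\psi^2$. Duhamel's formula reads
$$Y_t=P_tY_0+I_t,\qquad I_t(x)=\sum_y\int_0^tP_{t-s}(x,y)\,d\mathcal N_s(y).\tag{6.2}$$
The martingales $\mathcal N(y)$ have no common jumps. They jump at bounded rate, by at most $C_0N^{-1/2}Y_{s-}(y)$. In particular, $\bar Y_t:=\sum_x\pi(x)Y_t(x)$ is a martingale.

Let $\mathsf B(y,\ell)$ be the ball of radius $\ell$ around $y$ in $\{0,\dots,N\}$, and set $\lambda'=\lambda-(1-\sqrt q)^2$.

**Lemma 6.1.** *We have $|\lambda'|\le C_0N^{-2}$, and $\psi$ is within constant factors of a positive concave function. For $0<\ell\le2N$,*
$$\pi(\mathsf B(y,\ell))\ge c_0\max\big(\ell\,\pi(y),(\ell/N)^3\big).\tag{6.3}$$
*Moreover, there is a constant $a\in(0,\frac12]$ such that for $0<t\le S$,*
$$P_t(x,y)\le C_0\min\big((1+t)^{-1/2},(N^2/t)^{3/2}\pi(y)\big),\qquad P_S(x,y)\ge c_0\pi(y),\tag{6.4}$$
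$$\sum_y|P_t(x,y)-P_t(x',y)|\le C_0\big(|x-x'|/\sqrt t\big)^a.\tag{6.5}$$

*Proof.* The number $\lambda'$ is the minimum, over $u$ with $\sum wu^2=1$, of
$$\sqrt q\sum_x(u(x)-u(x-1))^2+w(0)b_0u(0)^2+w(N)b_Nu(N)^2.$$
Here $b_0=(1-\sqrt q)(\alpha-\gamma/\sqrt q-1+\sqrt q)$, and $b_N$ is symmetric. By (1.1), we have $\alpha-\gamma\ge-C_0N^{-1/2}$, so $b_0\ge-C_0/N$. The same holds for $b_N$. The inequality
$$u(0)^2\le\frac2\ell\sum_xu(x)^2+2\ell\sum_x(u(x)-u(x-1))^2$$
with $\ell=\lfloor c_0N\rfloor$ and its mirror image give $\lambda'\ge-C_0N^{-2}$. A tent function gives $\lambda'\le C_0N^{-2}$.

In the interior we have $\sqrt q\,\Delta\psi=-\lambda'\psi$, where $\Delta$ is the discrete Laplacian. If $\lambda'\ge0$, then $\psi$ is concave. Otherwise,
$$\psi(x)=\frac{\psi(0)\sinh(\omega(N-x))+\psi(N)\sinh(\omega x)}{\sinh(\omega N)}\qquad\text{with }\omega\le C_0/N,$$
which is comparable to a linear function. By concavity and (6.1), we have $\pi(\mathsf B)\asymp|\mathsf B|\max_{\mathsf B}\pi$ for every ball $\mathsf B$, the measure $\pi$ is doubling, and (6.3) holds.

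For $x\le z\le y$ in $\mathsf B$, concavity also gives $\pi(x)\pi(y)\le C_0\pi(z)\max_{\mathsf B}\pi$. With the Cauchy–Schwarz inequality, this yields the Poincaré inequality
$$\frac1{\pi(\mathsf B)}\sum_{x,y\in\mathsf B}\pi(x)\pi(y)(u(x)-u(y))^2\le C_0|\mathsf B|^2\sum_{z,z+1\in\mathsf B}\pi(z)(u(z+1)-u(z))^2.$$

By Delmotte's theorem [De], for a reversible chain with rates of order one, doubling and the Poincaré inequality imply the parabolic Harnack inequality. That is, for $\ell\ge1$, every non-negative solution $u$ of the heat equation on $[0,4\ell^2]\times\mathsf B(y,2\ell)$ satisfies
$$\sup_{[\ell^2,2\ell^2]\times\mathsf B(y,\ell)}u\le C_0\inf_{[3\ell^2,4\ell^2]\times\mathsf B(y,\ell)}u.$$
(To work on an infinite graph, take the product of the segment with $\mathbb Z$.)

Apply this to $u(s,z)=P_s(x,z)/\pi(z)$. Taking $\ell=\sqrt t$ and averaging over the ball gives $P_t(x,y)\le C_0\pi(y)/\pi(\mathsf B(y,\sqrt t))$, a bound which is trivial for $t<1$. With (6.3), this proves the upper bounds in (6.4). Taking $\ell=N$ gives the lower bound. Finally, (6.5) is the Hölder continuity of bounded solutions, the standard consequence of the Harnack inequality. ∎

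Define the Hölder norm
$$\|u\|_*=\|u\|+\max_{x\ne y}\frac{|u(x)-u(y)|}{(|x-y|/N)^{a/4}}.$$

**Lemma 6.2.** *(a) For every initial height function, all $x$ and all $t\le S$,*
$$\mathbb EY_S(x)\ge c_0\bar Y_0,\qquad\mathbb EY_S(x)^2\le C_0\bar Y_0^2,\qquad\operatorname{Var}\bar Y_t\le C_0\bar Y_0^2\sqrt t/N.$$
*(b) If $Y_0\le1$, then $\mathbb E\|I_t\|_*^{16}\le C_0(t/N^2)^2$ for $1\le t\le S$.*

*Proof.* We use Gronwall's lemma for the kernel $N^{-1}(t-s)^{-1/2}$, which costs only a constant factor for $t\le S$.

(a) The first bound follows from (6.4). Let $v(t)=\sum_x\pi(x)^2\,\mathbb EY_t(x)^2$. By (6.2), reversibility and (6.4),
$$v(t)\le C_0\bar Y_0^2\,t^{-1/2}+\frac{C_0}N\int_0^t\frac{v(s)}{\sqrt{t-s}}\,ds.$$
Hence $v(t)\le C_0\bar Y_0^2t^{-1/2}$. Since $\operatorname{Var}\bar Y_t\le C_0N^{-1}\int_0^tv(s)\,ds$, the third bound follows.

Next, let $U(t)=(t/N^2)^3\max_x\mathbb EY_t(x)^2$, and split the integral in (6.2) at $t/2$. For the initial term and for $s\le t/2$, use $P_{t-s}(x,y)\le C_0(N^2/t)^{3/2}\pi(y)$ and the bound on $v$. This gives
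$$U(t)\le C_0\bar Y_0^2+\frac{C_0}N\int_{t/2}^t\frac{U(s)}{\sqrt{t-s}}\,ds,$$
and hence the second bound.

(b) Fix $m\ge16$ with $m>4/a$, and let $y_m(t)=\sup_{s\le t}\max_x\|Y_s(x)\|_{L^m}$. The Burkholder–Rosenthal inequality gives
$$\|I_t(x)\|_{L^m}^2\le\frac{C_0}N\int_0^t\frac{y_m(s)^2}{\sqrt{t-s}}\,ds+\frac{C_0}N\,y_m(t)^2.$$
The last term accounts for the jumps, using $\int_0^S\sum_yP_s(x,y)^m\,ds\le C_0$. It follows that $y_m(S)\le C_0$ and $\|I_t(x)\|_{L^m}\le C_0(t/N^2)^{1/4}$.

By (6.4) and (6.5), we have $\sum_y(P_s(x,y)-P_s(x',y))^2\le C_0|x-x'|^as^{-(1+a)/2}$. The same inequality thus gives
$$\|I_t(x)-I_t(x')\|_{L^m}\le C_0(t/N^2)^{(1-a)/4}\big(|x-x'|/N\big)^{a/2}.$$
Here the jump term is absorbed, because $t\ge1$ and $|x-x'|\ge1$. As $(1-a)/4\ge\frac18$, Kolmogorov's criterion proves (b). ∎

### 6.2. Exit time of second class particles

*Proof of Theorem 1.3 under the assumptions of Theorem 1.2.* Let $Y$ and $Y^+$ belong to the processes started from $f_0$ and $f_0-2\cdot\mathbb 1_{[Q,N]}$. Let $E_{\mathsf L}$ and $E_{\mathsf R}$ be the events that the second class particle has exited by time $S$ on the left and on the right. Then
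$$Y^+_S(0)-Y_S(0)=(q^{-1}-1)Y_S(0)\mathbb 1_{E_{\mathsf L}},\qquad q^{-1}Y_S(N)-Y^+_S(N)=(q^{-1}-1)Y_S(N)\mathbb 1_{E_{\mathsf R}}.$$
Taking expectations and using (6.4), we get
$$\mathbb E\big[Y_S(0)\mathbb 1_{E_{\mathsf L}}+Y_S(N)\mathbb 1_{E_{\mathsf R}}\big]=\sum_{x\ge Q}P_S(0,x)Y_0(x)+\sum_{x<Q}P_S(N,x)Y_0(x)\ge c_0\bar Y_0.$$
By Lemma 6.2(a) and the Cauchy–Schwarz inequality, $\mathbb P(\tau_{\rm exit}\le S)\ge c_0$ for every initial state. We conclude by the Markov property. ∎

In particular, (5.2) also holds in the present regime.

**Lemma 6.3.** *Fix $p>0$.*

*(a) For every $\zeta>0$, there is $L\ge 1$ such that $\mathbb P(\mathcal D_{LS}>\zeta\sqrt N)\le p$.*

*(b) For every $L\ge1$, there is $r$ such that for every initial condition and every $t\in[S/2,LS]$,*
$$\mathbb P\big(r^{-1}\min Y_0\le Y_t(x)\le r\max Y_0\text{ for all }x\big)\ge1-p.$$

*(c) There is $r$ such that $\mu(\max Y\le r\min Y)\ge1-p$.*

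*Proof.* (a) Let $Y^{\mathbf 0}$ and $Y^{\mathbf 1}$ belong to the empty and the full initial configuration. Then
$$q^{-\mathcal D_S}=\frac{Y^{\mathbf 0}_S(0)\,Y^{\mathbf 1}_S(N)}{Y^{\mathbf 0}_S(N)\,Y^{\mathbf 1}_S(0)}.$$
By Lemma 6.2(a) and the Paley–Zygmund inequality, the events $\{Y^{\mathbf 0}_S(N)\ge c_0\bar Y^{\mathbf 0}_0\}$ and $\{Y^{\mathbf 1}_S(0)\ge c_0\bar Y^{\mathbf 1}_0\}$ each have probability at least $c_0$. By (M1), both are decreasing in the up clocks and increasing in the down clocks. They are therefore positively correlated, by Harris' inequality.

Bounding the two factors in the numerator by Markov's inequality, we get $\mathbb P(\mathcal D_S\le C_0\sqrt N)\ge c_0$. After a bounded number of independent attempts, we have $\mathcal D\le C_0\sqrt N$ with probability at least $1-p/2$. Now apply (5.2).

(b) For all $z>0$ and $s\ge0$, the function $2\log(ze^{-\lambda s}\psi)/\log q$ is $1$-Lipschitz by (6.1). Round its value at $x$ down to an integer with the parity of $x$. This gives a height function for which $z\le Y_s\le2z$. Start the process from it at time $s$, and let $j$ be a large constant. By Lemma 6.2(b), we have $z/2\le Y_{s+t/j}\le4z$, except with probability $C_0(L/j)^2$.

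Split $[0,t]$ into $j$ steps, and compare with such height functions by (M1). In each step, $\min Y$ decreases and $\max Y$ increases by a factor of at most $4$, except with probability $C_0(L/j)^2$. Choose $j$ with $C_0L^2/j\le p$, and set $r=4^j$.

(c) Start one copy with $1\le Y_0\le2$, and another from $\mu$. At time $LS$, combine (a) for $\zeta=1$ with (b) and (2.1). ∎

### 6.3. Proof of the upper bound

We use a second monotone coupling. Attach independent up and down clocks to every pair $(x,j)$. A ring of such a clock updates at $x$ exactly those height functions with $f(x)=j$. This preserves the order of height functions with the same parity.

*Proof of the upper bound in Theorem 1.2.* Let $n=\lceil\zeta\sqrt N\rceil$ for a small constant $\zeta$. Let $g_0\sim\mu$, shifted so that $q<\max Y_0\le1$, and let $g'_0=g_0+2n$. We claim that under the second coupling,
$$\mathbb P(g_S\ne g'_S)\le\tfrac15\tag{6.6}$$
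if $\zeta$ is small enough.

This implies the theorem. By Lemma 6.3(a) and (2.1), after time $LS$ of the basic coupling, any copy can with probability $0.99$ be shifted to lie between a stationary copy $g$ and $g+2n$. We then switch to the second coupling, and get $t^N_{\rm mix}(\frac14)\le(L+1)S$. Submultiplicativity extends the bound to every $p$.

*Step 1: a martingale.* Let $Y,Y'$ belong to $g,g'$. Then $M_t=\bar Y_t-\bar Y'_t$ is a non-negative martingale with $M_0\le C_0\zeta$, and it vanishes exactly when $g_t=g'_t$. Call $x$ a *corner* if it is an endpoint of the segment or a local extremum of $g_t$. Set
$$\mathcal X_t=\{x:g_t(x)<g'_t(x)\},\qquad\Gamma_t=\epsilon^2\sum_{x\in\mathcal X_t\text{ corner}}\pi(x)^2Y_t(x)^2.$$
At a corner $x\in\mathcal X_t$, the function $g$ moves alone at rate at least $c_0$. The resulting jump of $M$ has modulus at least $\epsilon\pi(x)Y_t(x)$, and at most $\epsilon\pi(x)Y_t(x)/q\le2M_t$.

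Let $\nu=2a/(a+12)\le\frac2{25}$. The quantity $(M+z)^\nu-M^\nu-\nu M^{\nu-1}z$ is non-positive for all $z\ge-M$. For $-M\le z\le2M$, it is at most $-c_0M^{\nu-2}z^2$. Itô's formula and localization therefore give
$$\mathbb E\int_0^S\mathbb 1_{\{M_t>0\}}M_t^{\nu-2}\,\Gamma_t\,dt\le C_0\zeta^\nu.\tag{6.7}$$

*Step 2: good times.* Let $\ell=\lceil\log^2N\rceil$. Call a time $t$ *good* if:

- $\min Y_t\ge1/r$ and $\|Y_t\|_*+\|Y'_t\|_*\le r$;
- every interval of $\ell$ points contains at least $\ell/r$ corners.

For large $r$, not depending on $\zeta$, each $t\in[S/2,S]$ is good with probability at least $0.95$. The first condition follows from Lemma 6.3(b,c), Lemma 6.2(b) and (6.5). For the second, note that $\rho_{\mathsf L}$ and $\rho_{\mathsf R}$ are bounded away from $0$ and $1$. Since $g$ is stationary, Lemma 2.1(b), a Chernoff bound and a union bound apply.

*Step 3: fluctuations at good times.* We show that at a good time with $M>0$,
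$$\Gamma\ge c_0N^{-2}M^{2-\nu}.\tag{6.8}$$
Let $\chi=\max(Y-Y')$. By the Hölder bound, $Y-Y'\ge\chi/2$ on a ball of radius $N(\chi/2r)^{4/a}$. So (6.3) gives $M\ge c_0\chi^{1+12/a}$, that is, $\chi^2\le C_0M^\nu$. We also have $M\ge\epsilon\min\pi/r\ge c_0N^{-7/2}$, and thus $\ell^3/N\le C_0M^\nu$.

Split $\mathcal X$ into maximal intervals, and call an interval long if it has at least $\ell$ points. By (6.1), the measure $\pi$ varies by a bounded factor over distance $2\ell$. The sum of $\pi^2$ over all long intervals is therefore at most a constant times its sum over their corners, and so at most $C_0N\Gamma$.

Every short interval contains a corner, since it contains an endpoint of the segment or a local minimum of $g$. So the sum of $\pi^2$ over all short intervals is at most $C_0\ell N\Gamma$. On these intervals we have $g'-g\le2\ell$, and hence $Y-Y'\le r\epsilon\ell$.

Applying the Cauchy–Schwarz inequality to both parts of $M=\sum_{\mathcal X}\pi\,(Y-Y')$ gives
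$$M^2\le C_0N^2\big(\chi^2+\ell^3/N\big)\Gamma\le C_0N^2M^\nu\,\Gamma,$$
which is (6.8).

*Step 4: conclusion.* With probability at least $0.9$, at least half of the times in $[S/2,S]$ are good. If in addition $M_S>0$, then by (6.8) the integral in (6.7) is at least $c_0$. Hence $\mathbb P(M_S>0)\le0.1+C_0\zeta^\nu$. None of the constants in Steps 1 to 4 depends on $\zeta$, so (6.6) follows. ∎

## 7. Lower bounds on the mixing times

In both regimes, we start from the empty configuration. We show that for every $p>0$, the total variation distance at a sufficiently small multiple of $T$ is at least $1-3p$.

*Proof of the lower bound in Theorem 1.1.* By Lemma 3.1(c), choose $r$ with $\mu(\operatorname{osc}g\le r\sqrt N)\ge1-p$. The process $(f_t)$ with $f_0=e_0$ is a slowed copy of $\mathsf F$. Let $t=\theta T$ with $\theta$ small, and let $y=\lfloor N/2\rfloor$. By Corollary 4.2 and Lemma 3.4(c), the following two statements hold with probability at least $1-2p$:

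- if $\operatorname{osc}f_t\le r\sqrt N$, then $f_t(y)=e_t(y)$;
- $e_t(y)-e_t(0)>r\sqrt N$.

Since $f_t(0)\le e_t(0)$, together they force $\operatorname{osc}f_t>r\sqrt N$. This distinguishes the law at time $t$ from $\mu$. ∎

*Proof of the lower bound in Theorem 1.2.* Let $u$ be a fixed smooth function of $x/N$ with values in $[0,1]$, equal to $0$ for $x\le N/4$ and to $1$ for $x\ge N/2$. The statistic
$$F=\frac1{\bar Y}\sum_x\pi(x)Y(x)u(x)$$
depends only on the configuration. By (6.3) and Lemma 6.3(c), there is $c_1>0$ with $\mu(F\ge c_1)\ge1-p$.

By Lemma 6.1, we have $|\Delta\psi|\le C_0N^{-2}\max\psi$, and hence $|\psi(x+1)-\psi(x)|\le C_0N^{-1}\max\psi$. Also, $\psi\ge c_0\max\psi$ on $[N/5,4N/5]$. The chain $P_t$ thus has drift $\mathcal O(1/N)$ on this interval, and $P_tu\le u+C_0t/N^2$.

For the empty configuration, $\pi(x)Y_0(x)$ is proportional to $w(x)\psi(x)q^{x/2}$. Since $\max\psi/\min\psi$ is polynomially bounded by (6.3), we have $F=o(1)$ at time $0$. By reversibility, at time $t=\theta N^2$,
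$$\mathbb E\sum_x\pi(x)Y_t(x)u(x)=\sum_x\pi(x)Y_0(x)P_tu(x)\le(C_0\theta+o(1))\,\bar Y_0.$$
By Lemma 6.2(a), we have $\bar Y_t\ge\bar Y_0/2$ with probability at least $1-C_0\sqrt\theta$. For small $\theta$, it follows that $F<c_1$ at time $t$ with probability at least $1-2p$. ∎
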